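\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Ac}{\mathcal A}
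\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Kc}{\mathcal K}
\newcommand{\inv}{^{-1}}

\begin{document}

\title[Polygonal complexes and convex cocompact subgroups]{Polygonal complexes and a Rips construction for convex cocompact subgroups of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider compact polygonal complexes with simple links that fold onto a polygon with at least five sides. We prove that the fundamental group of every such complex is virtually a convex cocompact subgroup of the mapping class group of a closed surface. This gives convex cocompact subgroups with Menger curve boundary and arbitrarily large conformal dimension. It also gives a Rips construction: every finitely presented group is virtually the quotient of a convex cocompact subgroup by a finitely generated normal subgroup. Consequently, a finitely generated purely pseudo-Anosov subgroup need not be finitely presented and can have unsolvable membership problem, and no algorithm decides whether such a subgroup is convex cocompact.
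\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two. A subgroup of $\Mod(S)$ is \emph{convex cocompact}, in the sense of Farb and Mosher \cite{FM}, if its orbits in Teichm\"uller space are quasiconvex. This holds exactly when the associated extension of $\pi_1S$ is word hyperbolic, and exactly when the subgroup is finitely generated and its orbit map to the curve graph is a quasi-isometric embedding \cite{FM,Ha,KL08}.

A basic problem is to say which groups occur. The examples in the literature are all virtually free. Kent and Leininger \cite{KL24} have found purely pseudo-Anosov surface groups, whose convex cocompactness is recorded as an open conjecture in \cite{DDLRS}. The shortage of examples is one motivation for the relative notions of \emph{parabolically} and \emph{reducibly geometrically finite} (PGF and RGF) subgroups \cite{DDLS,Ud}. Aougab, Bray, Dowdall, Hoganson, Maloni and Whitfield \cite{ABDHMW} construct many RGF subgroups from right-angled Artin groups and from reducible groups. These are free products of their peripheral subgroups, so their algebraic complexity resides in stabilizers of multicurves.

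Our aim is to show that convex cocompact subgroups, which have no peripheral structure at all, already form a large class that exhibits the classical pathologies of hyperbolic groups.

\subsection*{Polygonal complexes}
A \emph{folded $p$--gonal complex} is a compact connected $2$--complex that is the union of its faces, has a cellular map to a $p$--gon restricting to an isomorphism on each closed face, and has no two faces sharing two consecutive edges. The last condition says that vertex links are simple graphs. Any number of faces may meet along an edge.

\begin{introthm}\label{main-polygon}
Let $Y$ be a folded $p$--gonal complex with $p\ge5$. Then a finite-index subgroup of $\pi_1Y$ is isomorphic to a convex cocompact subgroup of $\Mod(S)$ for some closed surface $S$.
\end{introthm}

The central case is that of the graph products
\[
\Pi_q=\langle\, t_j\ (j\in\Z/5)\mid t_j^q=1,\ [t_j,t_{j+2}]=1\,\rangle ,\qquad q\ge2,
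\]
which are uniform lattices in Bourdon's right-angled hyperbolic buildings. The group $\Pi_2$ is virtually a surface group. Our interest is in the branching case $q\ge3$, where $\partial\Pi_q$ is a Menger curve of conformal dimension $1+\log(q-1)/\arccosh(3/2)$ \cite{Bo}.

\begin{corollary}\label{cor:menger}
There are convex cocompact subgroups of mapping class groups whose boundaries are Menger curves of arbitrarily large conformal dimension.
\end{corollary}

\subsection*{A Rips construction}
Rips \cite{Ri} showed that every finitely presented group is the quotient of a hyperbolic group by a finitely generated normal subgroup. Theorem~\ref{main-polygon} is flexible enough to reproduce this, up to finite index, among convex cocompact subgroups.

\begin{introthm}\label{main-rips}
For every finitely presented group $Q$ there are a closed surface $S$, a torsion-free convex cocompact subgroup $G\le\Mod(S)$, and an exact sequence
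\[
1\to K\to G\to Q'\to1
\]
in which $K$ is finitely generated and $Q'$ has finite index in $Q$.
\end{introthm}

Every subgroup of such a group $G$ is \emph{purely pseudo-Anosov}, meaning that all its nontrivial elements are pseudo-Anosov. Farb and Mosher \cite{FM} asked whether finitely generated purely pseudo-Anosov subgroups are always convex cocompact. The next theorem shows that the two classes are very far apart.

\begin{introthm}\label{main-wild}
There is a closed surface $S$ with the following properties.
\begin{enumerate}
\item Some finitely generated purely pseudo-Anosov subgroup of $\Mod(S)$ is not finitely presented.
\item Some finitely generated purely pseudo-Anosov subgroup of $\Mod(S)$ has unsolvable membership problem. In particular, its distortion has no recursive upper bound.
\item No algorithm decides, given a finite set generating a purely pseudo-Anosov subgroup of $\Mod(S)$, whether that subgroup is convex cocompact.
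\end{enumerate}
All the subgroups involved lie in a single convex cocompact subgroup.
\end{introthm}

For purely pseudo-Anosov groups, being PGF or RGF is equivalent to being convex cocompact, so these properties are undecidable as well. Kim \cite{Kim} gave a procedure that halts exactly on the convex cocompact subgroups, and (3) shows that it cannot be completed to a decision procedure. Earlier undecidability results for mapping class groups, such as those of Bridson \cite{Br}, come from products and right-angled Artin groups and involve reducible elements.

\begin{remark}
The genus of $S$ depends on $Y$ or $Q$, and we make no attempt to estimate it. Our groups have cohomological dimension at most two, and we do not address higher dimensions.
\end{remark}

\subsection*{The construction}
Like \cite{ABDHMW}, we start from the right-angled Artin subgroups of \cite{CLM,Ko}. Consider the Dehn twists about neighborhoods of the five sides of a pentagon on a sphere with five marked points. The commutator subgroup of $\Pi_q$ maps to the group they generate, but each wall stabilizer then fixes one of the five curves. This obstruction is intrinsic to right-angled Artin groups \cite{KMT}. We remove it by lifting to an irregular branched cover in which the five curves lift to boundaries of discs, and then forgetting the marked points. That irregular covers can kill twists in this way is classical \cite{BE}.

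There are two difficulties. First, twisting changes the cover, and the discs must persist. We arrange this by taking the monodromy in $\PSL_2(\Z/5^n)$, where the required property is visible modulo $25$. Second, forgetting points might create new reducible elements. To exclude this, we observe that the total space over an apartment of the building is tiled by copies of a right-angled polytope in $\Hy^4$, and we estimate areas there.

The area estimate adapts the proofs of the $6$--theorem by Agol \cite{Ag00} and Lackenby \cite{La}. From it we obtain a flaring inequality in the spirit of Bestvina--Feighn \cite{BF}, using the cochain method of Gersten \cite{Ge} and the quasimorphisms of Barge--Ghys \cite{BG}. The passage to general polygonal complexes uses labelings of walls, as in Haglund--Wise \cite{HW}. The idea of building Rips complexes from right-angled pentagons is due to Wise \cite{Wi}.

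\subsection*{Organization of the paper}
Section~\ref{s:background} collects background. Section~\ref{s:sparse} proves the area estimate in $\Hy^4$. Section~\ref{s:twist} relates twisting to the polytope, and Section~\ref{s:cover} constructs the cover. We treat the groups $\Pi_q$ in Section~\ref{s:flare} and deduce Theorem~\ref{main-polygon} in Section~\ref{s:walls}. Theorems~\ref{main-rips} and~\ref{main-wild} are proved in Section~\ref{s:rips}. Section~\ref{s:examples} contains examples.

\section{Background and notation}\label{s:background}

The index $j$ always ranges over $\Z/5$, and $\Z_5$ denotes the $5$--adic integers.

\subsection{Convex cocompactness and separability}
We use the following two theorems.

\begin{theorem}[Bestvina--Bromberg--Kent--Leininger \cite{BBKL}]\label{thm:BBKL}
A subgroup of $\Mod(S)$ is convex cocompact if and only if it is finitely generated, undistorted, and all its infinite-order elements are pseudo-Anosov.
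\end{theorem}

\begin{theorem}[Agol \cite{Ag13}, Haglund--Wise \cite{HW}]\label{thm:sep}
If a hyperbolic group acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, then its quasiconvex subgroups are separable.
\end{theorem}

\subsection{Bourdon buildings}
See \cite{Bo,Da} for this material. Fix $q\ge2$ and write $\Pi=\Pi_q$. Elements $x,x'\in\Pi$ are \emph{$j$--adjacent} if $x\inv x'\in\langle t_j\rangle\setminus\{1\}$. A \emph{gallery} is a sequence of consecutively adjacent elements. The building $I_q$ is a $\mathrm{CAT}(-1)$ complex with one regular right-angled pentagon for each element of $\Pi$. The sides of a pentagon have types $0,2,4,1,3$ in cyclic order, and $j$--adjacent pentagons share their side of type $j$. We write $a=(a_j)\colon\Pi\to(\Z/q)^5$ for the abelianization. Its kernel $\Pi'$ is torsion-free.

Let $B=\langle b_j\mid b_j^2=1,\ [b_j,b_{j+2}]=1\rangle$, a hyperbolic Coxeter group. An \emph{apartment} is a map $\Ac\colon B\to\Pi$ such that $\Ac(u)$ and $\Ac(ub_j)$ are $j$--adjacent for all $u$ and $j$. Every minimal gallery in $\Pi$ is the image under some apartment of a geodesic in $B$ starting at $1$.

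\subsection{A right-angled polytope}
There is a finite-volume right-angled polytope $P\subset\Hy^4$ with ten facets, dual to the rectified $4$--simplex \cite{PV}. Its facets are indexed by the two-element subsets of $\Z/5$, and two facets meet exactly when the subsets do. It has five ideal vertices, each incident to the six facets that omit a given element.

Let $f_j$ and $b_j$ be the reflections in the facets $\{j,j+1\}$ and $\{j+2,j+4\}$. They generate the right-angled Coxeter group $W$ with commutation relations
\[
[f_j,f_{j+1}]=[b_j,b_{j+2}]=1,\qquad [f_j,b_l]=1\quad(l\ne j).
\]
We write $|w|$ for word length in $W$. The translates $wP$ are \emph{chambers}, and their ideal vertices are \emph{cusps}. The ideal vertices $\xi_j$ of $P$ are pairwise inequivalent, with stabilizers
\[
W_j=\langle f_{j-1},f_{j+1}\rangle\times\langle f_j,b_j\rangle\times\langle b_{j-2},b_{j+2}\rangle\cong D_\infty^3 .
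\]
Killing the $f_j$ gives a retraction $W\to B$. Let $W^\circ\lhd W$ consist of the elements of its kernel that involve an even number of letters $f_j$. An element of $W^\circ$ is \emph{peripheral} if it fixes a cusp.

The group $W^\circ\cap W_j$ is $\Z^2\rtimes\{\pm1\}$, where $\Z^2$ is generated by the horospherical translations $f_{j-1}f_{j+1}$ and $(f_jb_j)^2$. Thus a nontrivial peripheral element is either a \emph{translation} or a \emph{half-turn} about a plane. Every nontrivial finite subgroup of $W^\circ$ is conjugate in $W$ to some $\langle f_jf_{j+1}\rangle$. Hence every half-turn in $W^\circ$ is peripheral, and a product of two distinct half-turns has infinite order.

\begin{lemma}\label{lem:cusps}
If $g\in W^\circ$ and a half-turn in $W^\circ$ fixes both cusps $\xi$ and $g\xi$, then $g\xi=\xi$.
\end{lemma}

\begin{proof}
After conjugating, the half-turn is $f_lf_{l+1}$. Its fixed plane is tiled by the translates of a face of $P$ under $\langle b_{l+2},b_{l+3},b_{l+4}\rangle$. So $\xi=u\xi_j$ and $g\xi=v\xi_j$ for some $j$ and some $u,v\in B$. Then $v\inv gu\in W_j$. The retraction to $B$ maps $W_j$ into itself, so $v\inv u\in W_j$.
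\end{proof}

\section{Sparse subgroups}\label{s:sparse}

\begin{definition}
A subgroup $\Lambda\le W^\circ$ is \emph{$L$--sparse} if no element of length at most $L$ is conjugate in $W$ to a translation in $\Lambda$, or to a product of two distinct half-turns in $\Lambda$.
\end{definition}

Fix a point $o$ in the interior of $P$. A word in the generators of $W$ determines a path from $o$ made of \emph{edge segments} $[wo,wto]$, where $t$ is a generator. Fix a $W$--invariant family of disjoint open horoballs $O_\xi$ at the cusps, so small that $O_\xi$ misses all edge segments and meets only chambers having $\xi$ as a vertex. Put $R=\arccosh 5$, and let $O'_\xi\subset O_\xi$ be the horoball at depth $R$.

For a translation $s$ fixing $\xi$, put $\Nc(s)=O'_\xi$. For a half-turn $s$, let $\Nc(s)$ be the open $R$--neighborhood of its fixed plane. These sets are convex.

\begin{lemma}\label{lem:sparse}
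For every $A>0$ there is $L$ such that the following hold whenever $\Lambda$ is $L$--sparse and $s,s'\in\Lambda$ are nontrivial and peripheral.
\begin{enumerate}
\item If $s$ is a translation, its translation length on $\partial\Nc(s)$ is at least $A$.
\item If $\Nc(s)$ meets $\Nc(s')$, then $s$ and $s'$ fix a common cusp.
\item If $g\in\Lambda$ and $\Nc(s)$ meets $g\Nc(s)$, then $s$ and $g$ fix a common cusp.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many conjugacy classes of translations violate (1). For (2), note that if $\Nc(s)$ meets $O'_\xi$ then $s$ fixes $\xi$: a half-turn with this property fixes a point of $O_\xi$. It remains to consider distinct half-turns whose neighborhoods meet outside $\bigcup O'_\xi$. Since $W$ acts cocompactly there, such pairs fall into finitely many conjugacy classes, which are excluded when $L$ is large.

Statement (3) is clear for a translation. For a half-turn, (2) gives a cusp $\xi$ fixed by $s$ and $gsg\inv$. Then $s$ fixes $\xi$ and $g\inv\xi$, so $g$ fixes $\xi$ by Lemma~\ref{lem:cusps}.
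\end{proof}

\begin{proposition}\label{prop:area}
There are constants $L_0,K_0$, and for each $b$ a constant $L(b)$, with the following properties. Let $\Lambda\le W^\circ$ be generated by its peripheral elements.
\begin{enumerate}
\item If $\Lambda$ is $L_0$--sparse, then every $\lambda\in\Lambda$ is a product of at most $K_0|\lambda|$ peripheral elements of $\Lambda$.
\item If $\Lambda$ is torsion-free and $L(b)$--sparse, then it has no nontrivial element of length at most $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $\Lambda$ satisfies the conclusions of Lemma~\ref{lem:sparse} with $A\ge4\pi$. Let $\lambda\in\Lambda$ be nontrivial, and write $\lambda=s_1\cdots s_r$ with each $s_i\in\Lambda$ peripheral and $r$ minimal. Let $D$ be a disc with a set $Z$ of $r$ interior marked points. The factorization defines a holonomy $\pi_1(D\setminus Z)\to\Lambda$ sending standard loops to the $s_i$ and $\partial D$ to $\lambda$. Minimality of $r$ implies:
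\begin{itemize}
\item[$(\dagger)$] No embedded subdisc containing at least two marked points has peripheral (possibly trivial) boundary holonomy.
\end{itemize}

Let $\widetilde D$ be the universal cover of $D\setminus Z$, and let $\widetilde Z$ be the set of lifts of marked points, regarded as ideal points of $\widetilde D$. The stabilizer of $z\in\widetilde Z$ is cyclic, and its positive generator has a nontrivial peripheral holonomy $s_z$. Triangulate $D$ with $|\lambda|$ boundary vertices and interior vertex set $Z$. There are fewer than $2r+|\lambda|$ triangles.

Define an equivariant map $\Phi\colon\widetilde D\to\Hy^4$ as follows. The boundary edges go to the edge segments of a shortest word for $\lambda$. Each $z\in\widetilde Z$ goes to a point of the fixed plane of $s_z$ if $s_z$ is a half-turn, and to its cusp if $s_z$ is a translation. Each triangle goes to the geodesic triangle spanned by the images of its vertices. The pulled-back area of $D$ is at most $\pi(2r+|\lambda|)$.

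Let $U_z$ be the component of $\Phi\inv(\Nc(s_z))$ that contains a neighborhood of $z$.

\begin{claim}\label{claim:disjoint}
The sets $U_z$, for $z\in\widetilde Z$, are pairwise disjoint.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\Diamond$}
Otherwise, choose paths in two of them, parameterized by $(0,1]$, that run from their ideal points to a common point and have projections in general position. Let $T_y(t)\subset U_y$ be the union of those translates of the two paths, restricted to $(0,t]$, that issue from $y\in\widetilde Z$. For small $t$ these sets are pairwise disjoint. Consider the first time at which two of them meet, say $T_y$ and $T_{y'}$. Then $\Nc(s_y)$ meets $\Nc(s_{y'})$.

Before that time the quotients of the sets $T_z(t)$ by the stabilizers $\stab(z)$ embed in $D$, disjointly for different marked points. So we may erase loops in $D$ without changing the ideal point from which a lift issues. In this way we obtain arcs from $y$ and $y'$ to the meeting point whose projections together form one of two figures.

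The first is an embedded arc joining distinct marked points. By Lemma~\ref{lem:sparse}(2), $s_y$ and $s_{y'}$ fix a common cusp, so a neighborhood of this arc violates $(\dagger)$.

The second is an embedded loop joined to one marked point by an embedded, possibly degenerate, tail. Then $y'=\gamma y$, where $\gamma$ is represented by the loop. By Lemma~\ref{lem:sparse}(3), $s_y$ and the holonomy of $\gamma$ fix a common cusp. Let $E$ be a regular neighborhood of the union of the tail and the disc bounded by the loop. Its boundary lies in the group generated by $\gamma$ and $\stab(y)$, and so has peripheral holonomy. Since $\gamma\notin\stab(y)$, the disc $E$ contains a second marked point. This again violates $(\dagger)$.
\end{proof}

It follows that the quotients $V_z=U_z/\stab(z)$ form $r$ disjoint open subsets of $D$.

\begin{claim}\label{claim:area}
If $V_z$ misses $\partial D$, then its area is at least $A$ when $s_z$ is a translation, and at least $4\pi$ when $s_z$ is a half-turn.
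\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\Diamond$}
As a point of $V_z$ approaches the frontier of $V_z$ in $D\setminus Z$, the distance from its image to $\partial\Nc(s_z)$ tends to zero. The closure of $V_z$ contains no other marked point.

Suppose $s_z$ is a translation. In upper half-space coordinates, forget the two horizontal directions orthogonal to the translation. This gives a $1$--Lipschitz map from $\Nc(s_z)/\langle s_z\rangle$ to a two-dimensional cusp of area at least $A$. The induced map from $V_z$ is proper, and it has degree $\pm1$, as one sees near $z$. So it is onto.

Suppose $s_z$ is a half-turn. Fermi coordinates give a $1$--Lipschitz map from $\Nc(s_z)$ to a normal disc of radius $R$, on which $s_z$ acts as $-1$. We get a proper map from $V_z\cup\{z\}$ to the quotient cone. Its degree modulo $2$ is the total holonomy, in $\langle s_z\rangle\cong\Z/2$, of the preimage of a generic circle about the cone point. That preimage bounds a compact subsurface containing $z$, so the degree is odd. The map is therefore onto, and the cone has area $\pi(\cosh R-1)=4\pi$.
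\end{proof}

An edge segment meets at most $K_1$ of the sets $\Nc(s)$, for a universal constant $K_1$, and it meets each in a connected set. By Claim~\ref{claim:disjoint}, at most $K_1|\lambda|$ of the sets $V_z$ meet $\partial D$. Therefore
\[
4\pi(r-K_1|\lambda|)\le\pi(2r+|\lambda|),
\]
which proves (1). If $\Lambda$ is torsion-free, then no $V_z$ meets $\partial D$, so $rA\le\pi(2r+|\lambda|)$. Taking $A>\pi(2+b)$ proves (2).
\end{proof}

\section{Twisting over an apartment}\label{s:twist}

\subsection{Pentads}
Let $\Delta=\langle\sigma_1,\dots,\sigma_5\mid\sigma_j^2=\sigma_1\cdots\sigma_5=1\rangle$ be the orbifold group of the sphere with five cone points of order two. Equivalently, it is the orientation-preserving subgroup of the reflection group of a right-angled pentagon.

\begin{definition}
A \emph{pentad} in a group is a tuple $m=(m_j)_{j\in\Z/5}$ such that each $\sigma_j(m)=m_jm_{j+1}\inv$ has square $1$. Put
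\[
\rho_j(m)=\sigma_{j-1}(m)\sigma_j(m)=m_{j-1}m_{j+1}\inv.
\]
The \emph{twist} $T_j$ replaces $m_j$ by $\rho_j(m)^2m_j$ and leaves the other entries alone.
\end{definition}

The twist $T_j$ conjugates $\sigma_{j-1}(m)$ and $\sigma_j(m)$ by $\rho_j(m)$ and fixes the other $\sigma_l(m)$. This is the effect of a Dehn twist about a curve surrounding two consecutive cone points. The operations $T_j$ and $T_{j+2}$ commute. Twists also commute with homomorphisms, and with multiplying all entries on the right by a common element.

Fix \emph{exponents} $k\colon\Z/q\to\Z$. Let $m^1$ be the standard pentad $(\sigma_j\sigma_{j+1}\cdots\sigma_5)_{j=1}^5$ in $\Delta$. Define pentads $m^x$ in $\Delta$, for $x\in\Pi$, by requiring that
\[
m^{x'}=T_j^{\,k(a_j(x'))-k(a_j(x))}\,m^x\qquad\text{whenever $x,x'$ are $j$--adjacent.}
\]
This rule is compatible with the relations of $\Pi$. Write $\sigma_j^x=\sigma_j(m^x)$ and $\rho_j^x=\rho_j(m^x)$. The assignment $\sigma_j\mapsto\sigma_j^x$ is an automorphism $\alpha_x$ of $\Delta$, induced by a product of Dehn twists.

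If $g\in\Pi'$, then $m^{gx}$ is obtained from $m^g$ by the twists that take $m^1$ to $m^x$. Since $m^g=\alpha_g(m^1)z_g$ for some $z_g\in\Delta$, we get
\begin{equation}\label{eq:equiv}
m^{gx}=\alpha_g(m^x)\,z_g\quad\text{and}\quad\alpha_{gx}=\alpha_g\alpha_x\qquad(g\in\Pi',\ x\in\Pi).
\end{equation}

\subsection{An action of $W$}
Let $N\le\Delta$ be a subgroup. Put $\Omega=(N\backslash\Delta)\times\{0,1\}$ and $\omega_0=(N,0)$. For $x\in\Pi$, let $\Gamma_x$ be the connected graph on $\Omega$ in which $(Ng,0)$ is joined to $(Ngm_j^x,1)$ by an edge labeled $j$.

Given an apartment $\Ac$, let $f_j$ act on $(\omega,u)\in\Omega\times B$ by moving $\omega$ along its $j$--edge in $\Gamma_{\Ac(u)}$, and let $b_j$ act by $(\omega,u)\mapsto(\omega,ub_j)$. \emph{This is a right action of $W$.} Indeed, $f_j$ and $f_{j+1}$ commute because $(\sigma_j^x)^2=1$. For $l\ne j$, the elements $f_j$ and $b_l$ commute because $T_l$ does not change $m_j$.

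The subgroup $W^\circ$ acts over $1\in B$ by
\[
((Ng,0),1)\cdot w=((Ng\,\theta_\Ac(w),0),1),
\]
where $\theta_\Ac\colon W^\circ\to\Delta$ is a homomorphism independent of $N$. Over $u\in B$ the same formula holds with the apartment $v\mapsto\Ac(uv)$. The map $\theta_\Ac$ sends half-turns to elements of order two, and it maps $W^\circ\cap\langle f_1,\dots,f_5\rangle$ isomorphically onto $\Delta$. The stabilizer of $(\omega_0,1)$ in $W$ is $\theta_\Ac\inv(N)$.

For a convex subset $\Pc\subset B$ containing $1$, let $\Lambda_\Pc\le\theta_\Ac\inv(N)$ be the group of elements spelled by loops at $(\omega_0,1)$ in the Schreier graph that stay in $\Omega\times\Pc$.

\begin{lemma}\label{lem:generate}
If $N$ is trivial or generated by involutions, then $\Lambda_\Pc$ is generated by its peripheral elements.
\end{lemma}

\begin{proof}
We work modulo the normal subgroup of $\Lambda_\Pc$ generated by its peripheral elements. Thus we may insert or delete any loop in $\Omega\times\Pc$ spelled in the generators of a single $W_j$.

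Consider an $f_j$--edge over $u\ne1$, and choose $ub_l\in\Pc$ shorter than $u$. If $l\ne j$, replace $f_j$ by $b_lf_jb_l$. If $l=j$, then by the definition of $T_j$ the edge has the same endpoints as a path $b_j(f_{j-1}f_{j+1})^{2e}f_jb_j$ for some $e\in\Z$, and we replace it by that path. By induction we may assume that all $f$--edges of a given loop lie over $1$. The $b$--paths between them are then trivial in $W$. What remains is an element of $W^\circ\cap\langle f_1,\dots,f_5\rangle\cong\Delta$ lying in $N$, and this is a product of half-turns in $\Lambda_\Pc$.
\end{proof}

\begin{lemma}\label{lem:inject}
Given $L$, suppose the differences $|k(c)-k(c')|$ for $c\ne c'$ are large enough. Then $\theta_\Ac(w)$ has infinite order for every apartment $\Ac$ and every infinite-order $w\in W^\circ$ with $|w|\le L$.
\end{lemma}

\begin{proof}
Take $N$ trivial and $\Pc=B$. The group $\ker\theta_\Ac$ is torsion-free, and it is generated by peripheral elements by Lemma~\ref{lem:generate}. A translation in it is conjugate to some $(f_{j-1}f_{j+1})^{i}(f_jb_j)^{2i'}$ that fixes a vertex $((g,0),u)$. This element acts there by $(\rho_j^{\Ac(u)})^{i-2ei'}$, where $e$ is one of the differences. Hence $i=2ei'$, and so $|i|\ge2|e|$. Thus $\ker\theta_\Ac$ is as sparse as we like, and Proposition~\ref{prop:area}(2) gives $\theta_\Ac(w^2)\ne1$. All torsion in $\Delta$ has order two.
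\end{proof}

\section{A $5$--adic branched cover}\label{s:cover}

We now choose the exponents and the surface. Condition (1) below says that the curve surrounding two consecutive cone points lifts to boundaries of discs, after any amount of twisting. Condition (2) says that the forgotten cone points are far apart in the total space.

\begin{proposition}\label{prop:cover}
There are exponents $k$ and a finite-index subgroup $\Delta_0\le\Delta$ with the following properties. Let $N\lhd\Delta_0$ be generated by the involutions of $\Delta_0$.
\begin{enumerate}
\item For all $x\in\Pi$, $g\in\Delta$ and $j$, the intersection of $g\inv Ng$ with $\langle\sigma_{j-1}^x,\sigma_j^x\rangle$ contains an involution and has index at most $[\Delta:\Delta_0]$ in the latter group.
\item For every apartment $\Ac$, the group $\theta_\Ac\inv(N)$ is $L_0$--sparse.
\item The closed surface $S$ underlying $\Hy^2/\Delta_0$ has genus at least two.
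\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a pentagon.} Model $\Hy^2$ on the hyperboloid $t^2-3|z|^2=1$ in $\mathbb R_{>0}\times\mathbb C$. The half-turn about $(t,z)$ is represented, in a conjugate of $\mathrm{SU}(1,1)$, by
\[
\begin{pmatrix}it&3z\\ \bar z&-it\end{pmatrix}.
\]
The points
\[
(1,0),\quad(2,1),\quad\tfrac1{\sqrt6}(6,3+i),\quad\tfrac1{\sqrt6}(6,1+3i),\quad(2,i)
\]
are the vertices of a convex pentagon whose sides have hyperbolic cosines $2$, $\frac{\sqrt6}2$, $3$, $\frac{\sqrt6}2$, $2$. The hyperbolic Pythagorean theorem shows that all its angles are right. The five half-turns therefore define a cocompact Fuchsian representation $\mu_0$ of $\Delta$, in which the elements $\sigma_{j-1}\sigma_j$ have squared traces $16,6,36,6,16$. The matrix entries lie in $\Z[i,1/\sqrt6]$, which embeds in $\Z_5$. We regard $\mu_0$ as a map to $\PSL_2(\Z_5)$. No infinite-order element of $\Delta$ has squared trace $4$ under $\mu_0$.

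Let $\Uc$ be the set of pentads in $\PSL_2(\Z_5)$ congruent to $\mu_0(m^1)$ modulo $25$.

\smallskip
\emph{Step 2: for $m\in\Uc$ and all $n$ and $j$, every point of $\mathbb P^1(\Z/5^n)$ is fixed by an involution $\rho_j(m)^e\sigma_j(m)$.} Choose a matrix $\rho$ representing $\rho_j(m)$ with trace $\tau\equiv-1$ modulo $5$. By Step 1, $\tau^2-1$ is five times a unit. The characteristic polynomial of $\rho$ is irreducible modulo $5$, and $\rho^3=(\tau^2-1)\rho-\tau$. So $\rho^3=1+5X$ with $X$ nonscalar modulo $5$, and $\rho$ has order $M=3\cdot5^{n-1}$ in $\PSL_2(\Z/5^n)$.

Every power of $\rho$ is a linear combination of $1$ and $\rho$, so by irreducibility it is scalar modulo $5^n$ if it fixes a point. Hence the $M$ involutions $\rho^e\sigma_j(m)$, for $0\le e<M$, have disjoint fixed sets. Each has trace zero, and so has two fixed points, because $-1$ is a square in $\Z_5$. This accounts for all $2M$ points.

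\smallskip
\emph{Step 3: the exponents.} We take $k=15\kappa$ with $\kappa\in\Z^q$. Since $\rho^{30}\equiv1$ modulo $25$, the resulting twists preserve $\Uc$. If $\kappa\in5^\nu\Z^q$, they also preserve the class of a pentad in $\Uc$ modulo $5^\nu$.

Let $w\in W^\circ$ have infinite order and $|w|\le L_0+2$. The element $\theta_\Ac(w)$ is computed from $m^{\Ac(1)}$ and $\kappa$ by a formula $\Theta(m,\kappa)$ that depends only on a word for $w$ and on the values of $a\circ\Ac$ along that word. So there are only finitely many such formulas. They are unchanged when the entries of $m$ are multiplied on the right by a common element. For $m\in\Uc$ put
\[
F(m,\kappa)=\prod_\Theta\bigl(\tr^2\Theta(m,\kappa)-4\bigr).
\]
Let $\mathcal R$ be the ring of power series $\sum_Ic_I(m)\kappa^I$ whose coefficients are continuous functions $\Uc\to\Z_5$ tending uniformly to zero. If $X$ is a matrix over $\mathcal R$ congruent to $1$ modulo $25$ and $e\in\mathcal R$, then $X^e=\sum_i\binom ei(X-1)^i$ converges over $\mathcal R$ and is again congruent to $1$ modulo $25$. Applying this to each twist in turn shows that $F\in\mathcal R$.

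The series $F$ is nonzero. Indeed, for $\kappa$ with large differences, each $\Theta(m^1,\kappa)=\alpha_{\Ac(1)}\inv\theta_\Ac(w)$ has infinite order by Lemma~\ref{lem:inject}, so $F(\mu_0(m^1),\kappa)\ne0$.

Let $F_d$ be the nonzero homogeneous part of $F$ of lowest degree $d$ in $\kappa$. Choose $m_*\in\Uc$ and $\kappa_*\in\Z^q$ with $F_d(m_*,\kappa_*)\ne0$. We have
\[
F(m,5^\nu\kappa_*)\in5^{\nu d}\bigl(F_d(m,\kappa_*)+5^\nu\Z_5\bigr).
\]
Fix $\nu$ large. By continuity, $F(m,5^\nu\kappa_*)$ has the same finite valuation for all $m\in\Uc$ congruent to $m_*$ modulo $5^\nu$. Fix $n\ge2$ greater than this valuation, put $k=15\cdot5^\nu\kappa_*$, and define $\mu\colon\Delta\to\PSL_2(\Z_5)$ by $\mu(\sigma_j)=\sigma_j(m_*)$.

Up to a common right factor, each $\mu(m^x)$ is obtained from $m_*$ by twists. It therefore lies in $\Uc$ and is congruent to $m_*$ modulo $5^\nu$. Consequently
\begin{equation}\label{eq:trace}
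\tr\mu(\theta_\Ac(w))\not\equiv\pm2\pmod{5^n}
\end{equation}
for every apartment $\Ac$ and every infinite-order $w\in W^\circ$ with $|w|\le L_0+2$.

\smallskip
\emph{Step 4: the subgroup.} Let $\Delta_0$ be the stabilizer, under $\mu$, of a point of $\mathbb P^1(\Z/5^n)$. By Step 2, the intersection of $g\inv\Delta_0g$ with the infinite dihedral group $\langle\sigma_{j-1}^x,\sigma_j^x\rangle$ contains an involution. It has index at most $[\Delta:\Delta_0]$, so it is itself infinite dihedral and is generated by involutions. Thus it lies in $g\inv Ng$, proving (1).

By (1), the stabilizer in $\theta_\Ac\inv(N)$ of any cusp contains a half-turn. So every translation in $\theta_\Ac\inv(N)$ is a product of two distinct half-turns in that group. If (2) fails, then such a product equals $vwv\inv$ with $|w|\le L_0$. Allowing $|w|\le L_0+2$, we may assume that $v$ has an even number of letters $f_j$. Then $w$ is a product of two distinct half-turns fixing a vertex $((Ng,0),u)$, and after changing the apartment $u=1$. Thus $\mu(\theta_\Ac(w))$ is a product of two matrices of trace zero with a common primitive eigenvector modulo $5^n$. Their eigenvalues are $\pm i$, so the product has trace $\pm2$ modulo $5^n$. This contradicts \eqref{eq:trace}.

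Finally, $[\Delta:\Delta_0]\ge M\ge15$ by Step 2, and each $\sigma_j$ fixes at most two cosets. The Riemann--Hurwitz formula gives $\chi(S)\le5-\frac12[\Delta:\Delta_0]<0$.
\end{proof}

\section{Flaring and the groups $\Pi_q$}\label{s:flare}

Fix $k,\Delta_0,N,S$ as in Proposition~\ref{prop:cover}, so that $\pi_1S=\Delta_0/N$. By \eqref{eq:equiv},
\[
G=\{g\in\Pi':\alpha_g(\Delta_0)=\Delta_0\}
\]
is a torsion-free subgroup of finite index in $\Pi$. Its action on $\Delta_0$ preserves $N$ and is induced by orientation-preserving homeomorphisms, so we get a homomorphism $G\to\Mod(S)$.

\begin{theorem}\label{thm:building}
This homomorphism is injective, and its image is convex cocompact.
\end{theorem}

Let $d_x$ be the metric on $\Omega$ given by $\Gamma_x$. For adjacent $x,x'$ the metrics $d_x$ and $d_{x'}$ are bi-Lipschitz equivalent, with constant depending only on $k$.

\begin{proposition}\label{prop:flare}
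There is $K$ such that for every minimal gallery $x_0,\dots,x_T$ in $\Pi$ and every $\omega\in\Omega$,
\[
\sum_{t=0}^Td_{x_t}(\omega_0,\omega)\le K\bigl(d_{x_0}(\omega_0,\omega)+d_{x_T}(\omega_0,\omega)+T\bigr).
\]
\end{proposition}

\begin{proof}
We express the left side as the value of a quasimorphism that is bounded on peripheral elements. In this proof, ``bounded'' means bounded independently of the gallery and of $\omega$. We may assume $T\ge1$.

\smallskip
\emph{A convex domain.} Choose an apartment $\Ac$ and a geodesic $1=u_0,\dots,u_T$ in $B$ with $\Ac(u_t)=x_t$. Let $\Pc$ be the convex hull of $\{1,u_T\}$, which is the union of the geodesics joining these elements. Since $B$ is hyperbolic, each $u\in\Pc$ is at bounded distance from $u_{|u|}$.

Let $V\subset W$ consist of the elements spelled by words all of whose prefixes retract into $\Pc$, and put $C=\bigcup_{w\in V}wP$. Consider the hyperplanes of $W$ whose reflections retract to reflections of $B$ that do not separate $1$ from $u_T$. The set $C$ is the closure of a component of their complement, so it is convex. It is preserved by $\Lambda=\Lambda_\Pc$, which is $L_0$--sparse and generated by peripheral elements, by Proposition~\ref{prop:cover}(2) and Lemma~\ref{lem:generate}.

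For $w\in V$ write $(\omega_0,1)\cdot w=(\omega(w),u(w))$. Both coordinates are $\Lambda$--invariant. For each cusp $\xi$ of a chamber of $C$, set $\omega(\xi)=\omega(w)$ for some $w\in V$ such that $wP$ has the vertex $\xi$, making the choices $\Lambda$--invariantly. For $v$ an element of $V$ or one of these cusps, put $y_v(t)=d_{x_t}(\omega_0,\omega(v))$, and extend $y_v$ piecewise linearly to $[0,T]$. We claim:
\begin{itemize}
\item[$(\ast)$] Let $w\in V$, and let $v$ be a cusp of $wP$ or an element of $V$ whose chamber meets $wP$. Then $|y_v(t)-y_w(t)|$ is bounded for $t$ within $5$ of $|u(w)|$.
\end{itemize}
Put $x=\Ac(u(w))$. The relevant $x_t$ are at bounded distance from $x$, so it suffices to bound $d_x(\omega(v),\omega(w))$. This is clear for chambers that meet, as they differ by at most four generators. For a cusp, $\omega(v)=\omega(ww')$ with $w'$ in some $W_j$. By Proposition~\ref{prop:cover}(1), the components of the subgraph of $\Gamma_x$ with labels $j-1,j,j+1$ have at most $2[\Delta:\Delta_0]$ vertices. Their vertex sets are unchanged by $T_j$ and $T_{j\pm2}$. So $\omega(w)$ and $\omega(ww')$ lie in the same component, which proves $(\ast)$.

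\smallskip
\emph{A one-form.} Choose a smooth function $\psi\ge0$ on $\Hy^4$ that is positive on $P$, is supported in the interior of the union of the chambers meeting $P$, and vanishes on $Wo\setminus\{o\}$. Normalize its translates by elements of $V$ to get a partition of unity $\{\psi_w\}_{w\in V}$ on $C$. Put $h=\sum_w|u(w)|\,\psi_w$. Choose a $W$--equivariant family of smooth functions $\varphi_\xi\colon\Hy^4\to[0,1]$, supported in $O_\xi$ and equal to $1$ on $O'_\xi$, and set $\varphi_w=(1-\sum_\xi\varphi_\xi)\psi_w$. By cocompactness, $dh$ and the $d\varphi_v$ are bounded outside $\bigcup O'_\xi$, and boundedly many $\varphi_v$ are nonzero near each point. Define a locally Lipschitz, $\Lambda$--invariant form on $C$ by
\[
\eta=\sum_v\varphi_v\;y_v(h)\,dh .
\]
On $C\cap O'_\xi$ it equals $y_\xi(h)\,dh$, which is the differential of a function of $h$. At any other point of a chamber $wP\subset C$,
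\[
d\eta=\sum_v\bigl(y_v(h)-y_w(h)\bigr)\,d\varphi_v\wedge dh
\]
is bounded, by $(\ast)$. By Stokes' theorem, the integral of $\eta$ around any geodesic triangle in $C$ is bounded by a constant $D$.

\smallskip
\emph{The estimate.} For $\lambda\in\Lambda$ put $\beta(\lambda)=\int_{[o,\lambda o]}\eta$. Then
\[
|\beta(\lambda\lambda')-\beta(\lambda)-\beta(\lambda')|\le D.
\]
If $s\in\Lambda$ is peripheral, then the sequence $\beta(s^i)$ is bounded, so $|\beta(s)|\le D$. This is clear for a half-turn. For a translation at $\xi$, the convex $s$--invariant set $C$ contains a point $z\in O'_\xi$, and the integral of $\eta$ over $[z,s^iz]$ vanishes. Proposition~\ref{prop:area}(1) now gives
\begin{equation}\label{eq:beta}
|\beta(\lambda)|\le2DK_0|\lambda|\qquad(\lambda\in\Lambda).
\end{equation}

Consider the loop in $\Omega\times\Pc$ that follows a geodesic of $\Gamma_{x_0}$ from $\omega_0$ to $\omega$, then $u_0,\dots,u_T$, then a geodesic of $\Gamma_{x_T}$ back to $\omega_0$, and then $u_T,\dots,u_0$. It has length $b=d_{x_0}(\omega_0,\omega)+d_{x_T}(\omega_0,\omega)+2T$ and spells some $\lambda\in\Lambda$. The integral of $\eta$ along the corresponding path of edge segments is within $Db$ of $\beta(\lambda)$.

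On an edge segment starting at $wo$, the form $\eta-y_w(h)\,dh$ is bounded by $(\ast)$, and $h(wo)=|u(w)|$. So, up to a bounded error for each segment, only the second leg of the loop contributes to the integral. Its contribution is
\[
\sum_{t=0}^{T-1}\tfrac12\bigl(d_{x_t}(\omega_0,\omega)+d_{x_{t+1}}(\omega_0,\omega)\bigr).
\]
By \eqref{eq:beta}, this is at most a bounded multiple of $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:building}]
The group $\pi_1S=\Delta_0/N$ acts freely and cocompactly on each $\Gamma_x$ from the left. Let $\ell_x(c)$ be the stable translation length of $c\in\pi_1S$ in $\Gamma_x$. By \eqref{eq:equiv}, each $g\in G$ induces an $\alpha_g$--equivariant isomorphism $\Gamma_x\to\Gamma_{gx}$, so $\ell_{gx}(\alpha_gc)=\ell_x(c)$. The function $\ell_1$ is comparable to hyperbolic length on $S$. Since $G$ has finite index in $\Pi$, there is $\epsilon>0$ with $\ell_x(c)\ge\epsilon$ for all $x$ and all $c\ne1$.

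Apply Proposition~\ref{prop:flare} to $\omega=c^i\omega_0$, divide by $i$, and let $i\to\infty$. For every minimal gallery we get
\begin{equation}\label{eq:flare}
\sum_{t=0}^T\ell_{x_t}(c)\le K\bigl(\ell_{x_0}(c)+\ell_{x_T}(c)\bigr).
\end{equation}

Suppose $g\in G$ is nontrivial and its image is not pseudo-Anosov. Replacing $g$ by a power, we may assume it fixes the conjugacy class of some $c\ne1$. Applying \eqref{eq:flare} to a minimal gallery from $1$ to $g^i$ gives $\epsilon T\le2K\ell_1(c)$, which fails for large $i$. Hence $G$ injects and is purely pseudo-Anosov.

Now fix $c\ne1$, let $x_0,\dots,x_T$ be a minimal gallery from $1$ to $g\in G$, and put $\Sigma_t=\sum_{i\le t}\ell_{x_i}(c)$. For $t\ge2K\ell_1(c)/\epsilon$, inequality \eqref{eq:flare} gives $\ell_{x_t}(c)\ge\Sigma_t/2K$, and so $\Sigma_t\ge(1+1/2K)\Sigma_{t-1}$. Thus $\ell_1(\alpha_g\inv c)=\ell_g(c)$ is at least exponential in $T$. It is at most exponential in the word length of $g$ in $\Mod(S)$. Hence $G$ is undistorted, and Theorem~\ref{thm:BBKL} applies.
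\end{proof}

This proves Corollary~\ref{cor:menger}.

\section{Walls and the proof of Theorem~\ref{main-polygon}}\label{s:walls}

\begin{proposition}\label{prop:embed}
If $Y$ is a folded $p$--gonal complex with $p\ge5$, then a finite-index subgroup of $\pi_1Y$ embeds as an undistorted subgroup of some $\Pi_q$.
\end{proposition}

\begin{proof}
In the tiling of $\Hy^2$ by right-angled pentagons, $p-4$ consecutive tiles along one side of a line form a right-angled $p$--gon. Subdivide every face of $Y$ in this pattern. The old links are unchanged and the new ones are complete bipartite graphs, so we may assume $p=5$. Make each face a regular right-angled pentagon, with sides typed as in $I_q$. Links are simple and bipartite, so the universal cover $X$ is $\mathrm{CAT}(-1)$. Cutting each face into five squares shows that Theorem~\ref{thm:sep} applies to $\pi_1Y$.

\smallskip
\emph{Walls and sides.} A \emph{wall} of type $j$ is a component of the union of the edges of type $j$. It is a convex tree. Its \emph{sides} are the components of its complement. The same terms apply to $I_q$. We need two facts about a geodesic $\gamma$ in $X$ whose endpoints lie in the interiors of faces.
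\begin{enumerate}
\item[(i)] If $\gamma$ meets a wall, it enters and leaves through different sides.
\item[(ii)] After leaving a wall of type $j$, the geodesic $\gamma$ meets no wall of type $j$ until it has met one of type $j\pm1$.
\end{enumerate}
For (i), sides correspond to components of the boundary of a regular neighborhood of the wall. As links are simple, each component immerses in the wall, and hence embeds. So at a vertex of the wall, the link of the closure of a side is the star of one vertex in a graph of girth at least four. The closure is therefore convex. A direction pointing into the side makes an angle less than $\pi$ with every direction in the closure, so a geodesic between two points of the side cannot touch the wall. For (ii), the union of the faces meeting a wall of type $j$ contains no other edge of type $j$, and its frontier consists of edges of types $j\pm1$.

\smallskip
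\emph{A map to the building.} Fix $L>0$. There are finitely many $\pi_1Y$--orbits of pairs of sides of a common wall that both meet some ball of radius $L$. The stabilizer of a side acts cocompactly on the subtree along which it meets its wall, so it is quasiconvex and hence separable. Thus there is a finite-index normal subgroup $H\le\pi_1Y$ such that the two sides in any such pair lie in different $H$--orbits. Label the $H$--orbits of sides by distinct elements of $\Z/q$, for some $q\ge2$. For a wall $E$ and a face $F$, let $c(E,F)$ be the label of the side of $E$ containing $F$.

If faces $F,F'$ intersect, then at most two walls separate them, and if there are two, their types differ by $\pm2$. Put
\[
\delta(F,F')=\prod_Et_{\mathrm{type}(E)}^{\,c(E,F')-c(E,F)}\in\Pi_q ,
\]
the product being over those walls. For three faces with a common point, $\delta(F,F')\delta(F',F'')=\delta(F,F'')$. Since $X$ is simply connected, there is a map $\phi$ from faces to $\Pi_q$ with $\phi(F')=\phi(F)\delta(F,F')$, unique up to left multiplication. It induces a type-preserving cellular map $\phi\colon X\to I_q$, equivariant under a homomorphism $H\to\Pi_q$.

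For a wall $E$ of type $j$, let $\hat E$ be the wall of $I_q$ containing $\phi(E)$. The faces meeting $\hat E$ form a coset of $\langle t_j\rangle\times\langle t_{j-2},t_{j+2}\rangle$, and the $t_j$--coordinate determines the side of $\hat E$. So sides of $E$ with different labels are mapped, near $E$, into different sides of $\hat E$.

\smallskip
\emph{The map is a quasi-isometric embedding.} Let $\gamma$ be as above, of length at most $L$. If $\gamma$ meets $E$, then by (i) the path $\phi\gamma$ enters and leaves $\hat E$ there through different sides. We claim that it never returns to $\hat E$, and argue by induction on the number of walls met afterwards.

Let $E$ have type $j$, and let $E'$ be the first wall of type $j\pm1$ met after $E$. If there is none, we are done by (ii). Between $E$ and $E'$, the path $\phi\gamma$ meets no wall of type $j$ or $j\pm1$. The walls $\hat E$ and $\hat E'$ are disjoint, because of their types. So $\hat E$ lies in the side from which $\phi\gamma$ enters $\hat E'$. The path leaves $\hat E'$ through a different side, and by induction it stays there. This proves the claim.

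Applying the claim in both directions, we see that the walls met by $\gamma$ give distinct walls of $I_q$ separating the endpoints of $\phi\gamma$. The number of walls met by $\gamma$ is bounded below by a linear function of its length. The number of walls separating two points of $I_q$ is bounded above by a linear function of their distance, as one sees in an apartment containing them. These functions do not depend on $L$ or $q$. So $\phi$ sends geodesics to local quasigeodesics, on the scale $L$, with constants independent of $L$. Since $I_q$ is $\mathrm{CAT}(-1)$, for $L$ large $\phi$ is a quasi-isometric embedding, by the local-to-global principle \cite[Chapitre 3]{CDP}. As $H$ is torsion-free, $H\to\Pi_q$ is injective and undistorted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-polygon}]
Let $H\le\Pi_q$ be as in Proposition~\ref{prop:embed} and $G\le\Pi_q$ as in Theorem~\ref{thm:building}. Then $H\cap G$ has finite index in $\pi_1Y$. It is purely pseudo-Anosov and undistorted in $\Mod(S)$, so it is convex cocompact by Theorem~\ref{thm:BBKL}.
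\end{proof}

\section{The Rips complex and the proofs of Theorems~\ref{main-rips} and~\ref{main-wild}}\label{s:rips}

\begin{proof}[Proof of Theorem~\ref{main-rips}]
Present $Q$ with a finite generating set $X$ carrying a fixed-point-free involution $x\mapsto\bar x$, the relators $x\bar x$, and finitely many relators of length three. We build a folded pentagonal complex $Y$ with vertices $v_i$, for $i\in\Z/5$. An edge in \emph{position} $i$ runs from $v_{i-1}$ to $v_i$, and each face has one edge in each position. Edges carry labels in $X\cup\{1\}$.

Let $M$ be a large prime. In each position $i$, take $M$ \emph{basic} edges labeled $1$ and, for each $x\in X$, an edge $o_{x,i}$ labeled $x$ and an edge $c_{x,i}$ labeled $\bar x$. For each relator $xyz$, take three further edges in positions $1,2,3$, labeled $x,y,z$. Attach the following faces, where each $*$ denotes a new edge labeled $1$:
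\begin{enumerate}
\item[(a)] $o_{x,i}\;e\;c_{x,i+2}\;{*}\;{*}$, for all $x,i$ and each basic edge $e$ in position $i+1$;
\item[(b)] $e\;c_{x,i+1}\;{*}\;{*}\;{*}$, for all $x,i$ and each edge $e$ labeled $x$ in position $i$;
\item[(c)] for each relator $xyz$, its three edges followed by ${*}\;{*}$;
\item[(d)] for each new edge $*$ above, a face consisting of it and four basic edges.
\end{enumerate}
There are $O(M)$ faces of kind (d), so we may assign them distinct pairs $(r,s)\in(\Z/M)^2$. Index the basic edges in each position by $\Z/M$, and let such a face use the edge $r+is$ in position $i\in\{1,\dots,5\}$. Then two basic edges determine at most one face of kind (d). It is immediate that no other pair of consecutive edges occurs twice. So $Y$ is a folded pentagonal complex.

Let $\Kc$ be the subgroupoid of the fundamental groupoid of $Y$ generated by the basic edges. Its vertex group $K_Y\le\pi_1Y$ is finitely generated. By (d), $\Kc$ contains all edges labeled $1$. By (b), $e\,c_{x,i+1}\in\Kc$ for each edge $e$ labeled $x$ in position $i$. With (a), this gives $o_{x,i}\,e\,o_{x,i+1}\inv\in\Kc$ for each basic edge $e$ in position $i+1$. So conjugation by $o_{x,i}$ sends loops in $\Kc$ to loops in $\Kc$. The same then holds for each edge $e$ labeled $x$ in position $i$, since $e\in\Kc\,o_{x,i}$. It also holds for $e\inv$, since $e\inv\in c_{x,i+1}\Kc$ and $c_{x,i+1}$ is an edge labeled $\bar x$. Hence $K_Y$ is normal.

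The quotient $\pi_1Y/K_Y$ is obtained by killing the edges labeled $1$. Relations (a) and (b) then identify edges with equal labels and impose $x\bar x=1$, while (c) imposes the other relators. So $\pi_1Y/K_Y\cong Q$. Let $G\le\pi_1Y$ be given by Theorem~\ref{main-polygon}, let $K=G\cap K_Y$, and let $Q'$ be the image of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-wild}]
We use the following classical facts; see \cite{Mi}. For a free group $F$ of sufficiently large finite rank, some finitely presented quotient of $F$ has unsolvable word problem. Moreover, by the Adian--Rabin construction, no algorithm decides from a finite set of relators in $F$ whether the quotient is finite. For a finitely presented quotient $E$ of $F$, Mihailova's subgroup
\[
M(E)=\{(u,v)\in F\times F:u=v\text{ in }E\}
\]
has an explicit finite generating set and has index $|E|$. Its membership problem is unsolvable if the word problem of $E$ is. It is not finitely presented if $E$ is an infinite proper quotient of $F$ \cite{Gr}.

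Apply Theorem~\ref{main-rips} to $Q=F\times F$, and let $H(E)\le G$ be the preimage of $M(E)\cap Q'$. It is purely pseudo-Anosov. A finite generating set can be computed from the relators of $E$: find generators of $M(E)\cap Q'$ by Schreier's method, lift them to $G$, and add generators of $K$.

Take $E$ with unsolvable word problem. The finite-index subgroup $M(E)\cap Q'\cong H(E)/K$ of $M(E)$ is not finitely presented and has unsolvable membership problem in $Q'$. As $K$ is finitely generated, $H(E)$ is not finitely presented, and its membership problem in $G$ is unsolvable. A recursive bound on its distortion in $\Mod(S)$ would solve that problem, since $\Mod(S)$ has solvable word problem. This proves (1) and (2).

For (3), note that $K$ is infinite, because $G$ is hyperbolic and $Q'$ is not. If $H(E)$ is convex cocompact, then it is undistorted, and hence quasiconvex, in $G$. It contains the infinite normal subgroup $K$, so its limit set is all of $\partial G$ and it has finite index. Conversely, finite-index subgroups of $G$ are convex cocompact. Thus $H(E)$ is convex cocompact if and only if $E$ is finite.
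\end{proof}

\section{Examples}\label{s:examples}

\begin{example}[Polygons of finite groups]
Consider a polygon of finite groups with at least five sides, in which the two edge groups at each vertex intersect exactly in the face group. It is developable, with $\mathrm{CAT}(-1)$ development \cite[Chapter II.12]{BH}. Its fundamental group is hyperbolic and cubulated, so it is virtually torsion-free by Theorem~\ref{thm:sep}. The quotient of the development by a torsion-free finite-index subgroup is a folded complex. So Theorem~\ref{main-polygon} applies to all these groups, including all graph products of finite groups over cycles of length at least five. Their Euler characteristics can have either sign. For instance, $\chi(\Pi_q)=1-5(q-1)/q^2$ is positive for $q\ge4$.
\end{example}

\begin{example}[The hypotheses of Theorem~\ref{main-polygon}]
A torus tiled by four squares is a folded $4$--gonal complex, and $\Z^2$ is not hyperbolic. So the hypothesis $p\ge5$ is needed. Subdividing one side of the square makes the same torus fold onto a pentagon, with pairs of faces sharing two consecutive edges. So the links must be required to be simple.
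\end{example}

\begin{example}[The role of the irregular cover]
Suppose $\Delta_0$ were torsion-free, so that $N$ is trivial. For $g\in G\cap\langle t_{j-2},t_{j+2}\rangle$, the automorphism $\alpha_g$ fixes $\sigma_{j-1}\sigma_j$, and hence fixes a nontrivial element of $\pi_1S$. So this wall subgroup would contain no pseudo-Anosov element. Proposition~\ref{prop:cover}(1) ensures that the invariant curves bound discs in $S$, and it is this that yields the bound $(\ast)$ at the cusps.
\end{example}

\end{document}
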